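# Optimal lifting and typical distances for all lattices in higher-rank simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Sarnak's optimal lifting conjecture, in the general form given by Golubev and Kamber, for every lattice in a simple group of rank at least two. The result holds for all finite-index subgroups, with a power saving in the exceptional set. We also determine the typical distance in every higher-rank locally symmetric space of large volume with irreducible universal cover, and we obtain optimal Diophantine exponents. The proof uses no automorphic forms. It adapts the stationary-limit method of Frączyk and Gelander.

## 1. Introduction

Throughout, $k$ is a local field of characteristic zero. The group $G$ is the group of $k$-points of a connected, simply connected, almost $k$-simple group of $k$-rank at least $2$. Write $\mathbf a(g)$ for the Cartan projection and $S^+$ for the closed positive chamber of a maximal split torus. Let $\delta$ be the modular character of the minimal parabolic subgroup, normalized so that $\delta\ge1$ on $S^+$.

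A lattice $\Gamma<G$ has roughly $\delta(a)$ elements with Cartan projection near $\mathbf a(a)$. If $\Gamma$ acts transitively on a finite set $X$, these elements can join most pairs of points only when $\delta(a)\gtrsim|X|$. The *optimal lifting property* says that $\delta(a)\ge|X|^{1+\varepsilon}$ suffices.

Sarnak [Sa] proved this for $\mathrm{SL}_2(\mathbb Z)\to\mathrm{SL}_2(\mathbb Z/q)$. Golubev and Kamber [GK, §§1–2] conjectured it for all congruence subgroups of arithmetic lattices in almost simple, simply connected Lie groups.

### Previous results

Property (T) gives lifting with a non-optimal exponent. For cocompact lattices with a spectral gap, the optimal exponent follows from Sarnak's spherical density hypothesis, or from an equivalent lattice-point bound [GK, Lu]. That hypothesis is open in general. The main unconditional results in higher rank are these.

- Optimal lifting holds for principal congruence subgroups of $\mathrm{SL}_n(\mathbb Z)$. For squarefree level this is due to Assing–Blomer [AB], with an input of Jana–Kamber. Assing–Blomer–Nelson [ABN] treat all levels and transfer the density theorem to certain cocompact inner forms.
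- It holds for $\mathrm{SL}_3(\mathbb Z)$ acting on points and flags modulo a prime [KL], and for $\mathrm{SL}_n(\mathbb Z)$ acting on full flags modulo a prime [As1].
- Optimal mixing and distance results hold for Ramanujan complexes [LLP], and for complexes attached to definite Gross inner forms of $\mathrm{SO}_5$ [EGG].
- Density theorems are known for particular families in $\mathrm{Sp}_4$ [Ma, As2].

### New results

**Theorem 1 (optimal lifting).** There is $c=c(G)>0$ with the following property. Let $\Gamma<G$ be a lattice and let $0<\varepsilon<1$. Let $\Gamma$ act transitively on a finite set $X$, with $|X|$ sufficiently large in terms of $\Gamma$ and $\varepsilon$. Let $a\in S^+$ satisfy $\delta(a)\ge|X|^{1+\varepsilon}$. Then for all but $|X|^{2-c\varepsilon}$ pairs $(x,x')\in X^2$ there is $\gamma\in\Gamma$ with
$$\gamma x=x',\qquad \|\mathbf a(\gamma)-\mathbf a(a)\|<\varepsilon\|\mathbf a(a)\|.$$

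This proves the optimal lifting conjecture of [GK] in rank at least two. No congruence condition is needed.

Here is the version for norms. Let $\tau$ be a nontrivial rational representation of $G$. Define $\mathfrak d$ by $\operatorname{vol}\{g:\|\tau(g)\|\le R\}=R^{\mathfrak d+o(1)}$. By the Cartan decomposition, there is a ray in $S^+$ along which $\delta(a)\asymp\|\tau(a)\|^{\mathfrak d}$. Theorem 1 therefore joins almost all pairs by elements with
$$\|\tau(\gamma)\|\le|X|^{(1+\varepsilon)/\mathfrak d}.$$
Counting shows that the exponent $1/\mathfrak d$ is optimal. For example, for $n\ge2$, almost every element of $\mathrm{Sp}_{2n}(\mathbb Z/q)$ has an integral symplectic lift with entries at most $q^{(2n+1)/(n+1)+\varepsilon}$.

**Theorem 2 (typical distance).** Let $\mathbb X$ be an irreducible symmetric space of noncompact type and rank at least $2$, with volume entropy $h$. There is $c>0$ such that the following holds for every $0<\varepsilon<1$. If $M=\Gamma\backslash\mathbb X$ has finite volume $v\ge v_0(\mathbb X,\varepsilon)$, then
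$$(1-\varepsilon)\frac{\log v}{h}\le d_M(x,x')\le(1+\varepsilon)\frac{\log v}{h}$$
for all but a proportion $v^{-c\varepsilon}$ of the pairs $(x,x')\in M^2$.

The bound is uniform over all commensurability classes.

**Theorem 3 (Diophantine exponents).** Let a connected Lie group $G'$ act transitively and isometrically, with compact stabilizers, on a Riemannian manifold $Y$ of dimension $d\ge1$. Let $\Gamma<G\times G'$ be a lattice with dense projection to $G'$. Then for almost every $(x,x')\in Y^2$,
$$\min\{\|\tau(\gamma)\|:(\gamma,\gamma')\in\Gamma,\ d_Y(\gamma'x,x')\le r\}=r^{-d/\mathfrak d+o(1)}\qquad(r\to0).$$

Ghosh–Gorodnik–Nevo [GGN] obtain the optimal exponent under a temperedness assumption. The case of $\mathrm{SL}_n(\mathbb Z[1/p])$ acting on $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$ is due to Jana–Kamber [JK] for $n\le3$ and to Assing–Jana [AJ] for $n\ge4$.

Theorem 3 also covers $Y=\mathrm{SL}_n(\mathbb R)$ for $n\ge3$, a problem raised in [JK]. Applied to spin groups, it proves the conjecture in [JK, §2] on $\mathrm{SO}_{n+1}(\mathbb Z[1/p])$ acting on the sphere $S^n$.

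We do not prove the density hypothesis, and we say nothing about rank one. The size thresholds in our theorems are ineffective.

### Method

Frączyk and Gelander [FG] average a discrete subgroup along a bi-$K$-invariant random walk, pass to a stationary limit, and apply the Nevo–Zimmer theorem. This produces large embedded balls. The effective version in [GMSY] gives radii that are iterated logarithms, whereas we need information at distance $\log v$.

We apply the same procedure to the *density* of a long random path in the quotient. Before the path has spread out, its endpoints then determine at least one partial flag of its initial direction (§4). We deduce that a typical segment of a flat can be lengthened in some coordinate direction without exponentially increasing the number of segments with the same endpoints (§§5–7). A combinatorial argument then reaches segments of every shape (§8).

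The space of Radon–Nikodym derivatives used in §4 goes back to [KV]. The box masses in §5 are modelled on leafwise measures, as in [EK].

## 2. Notation and quoted results

Let $S$ be the group of $k$-points of a maximal split torus, and let $Z$ be its centralizer. Let $\Delta$ be the set of simple restricted roots; its Dynkin diagram is a tree. Let $N^+$ and $N$ be the unipotent groups of the positive and negative roots, and put $P=ZN^+$.

For $\beta\in\Delta$, let $Q_\beta\supset P$ be the maximal parabolic subgroup whose Levi factor has simple roots $\Delta\setminus\{\beta\}$. For nonempty $J\subset\Delta$, put $P_J=\bigcap_{\beta\in J}Q_\beta$.

Let $o$ be a point in the flat of $S$ in the symmetric space, or a special vertex in the apartment of $S$ in the building. Let $K$ be its stabilizer. Put $|g|=d(o,go)=\|\mathbf a(g)\|$ and $B_R=\{g:|g|\le R\}$.

Let $m$ be a Haar measure on $G$, and let $\nu_0$ be the $K$-invariant probability measure on $G/P$. Fix a large $\lambda$, and let $\mu$ be the probability measure with density proportional to $e^{-\lambda|g|}$. "Stationary" always means $\mu$-stationary.

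We use four known facts.

**(F1)** We have $G=KP$. Bi-$K$-invariant measures commute under convolution. For $a\in S^+$ and $R\ge1$, we have $m(B_RaB_R)\asymp_R\delta(a)$.

**(F2)** There is an integer $p$ such that, for every unitary representation $\pi$ of $G$ without invariant vectors, $\pi^{\otimes p}$ embeds in a multiple of the regular representation [Co, Oh]. So no closed nonamenable subgroup has almost invariant vectors in $\pi$. Taking direct sums gives two uniform statements, where $f^G$ is the projection of $f$ to the invariant vectors.

- **(a)** For each closed nonamenable $L<G$ there are $R,C$ such that, in every unitary representation of $G$,
$$\|f-f^G\|\le C\sup_{q\in L\cap B_R}\|qf-f\|.$$
- **(b)** There is $\rho<1$ such that $\|\pi(\mu)\|\le\rho$ and $\|\pi(\mu_0)\|\le\rho$ whenever $\pi$ has no invariant vectors. Here $\mu_0$ is the normalized restriction of $\mu$ to a fixed large ball $B_{R_0}$.

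**(F3)** The Poisson boundary of $\mu$ is $(G/P,\nu_0)$ [Fu; BS, §5]. Every stationary measure on a compact $G$-space is the $K$-average of a $P$-invariant measure. The only $P$-invariant probability measure on $G/Q_\beta$ is the point mass at $eQ_\beta$. Hence every stationary measure on $(G/Q_\beta)^2$ is carried by the diagonal.

**(F4)** An ergodic stationary probability $G$-space is either measure preserving or admits a measurable equivariant map to some $G/Q_\beta$. For Lie groups this is the Nevo–Zimmer theorem [NZ, Theorem 1]. For general $k$ it is [BBH, Theorem C], applied to the Poisson transform.

## 3. Bi-invariant random measures

Call a random Radon measure $\kappa$ on $G$ *admissible* if $\mathbb E\kappa=m$ and its law is invariant and ergodic under the two-sided translations $\kappa\mapsto x\kappa y$. The main example is a multiple of counting measure on a random two-sided translate of a lattice.

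The *Palm measure* $\mathbb P^0$ is defined by
$$\mathbb E^0f=\mathbb E\int f(g^{-1}\kappa)\varphi(g)\,d\kappa(g),$$
where $\varphi$ is any probability density on $G$. Left invariance makes this independent of $\varphi$ and gives Campbell's formula
$$\mathbb E\int f(\kappa,g)\,d\kappa(g)=\int\mathbb E^0f(g\kappa,g)\,dm(g).\tag{1}$$
Right invariance makes $\mathbb P^0$ invariant under conjugation.

Let $\mathbb P_\varphi$ be the probability measure $\varphi(g)\,\kappa(dg)\,\mathbb P(d\kappa)$ on pairs $(\kappa,g)$. If $(\kappa,g)\sim\mathbb P_\varphi$ and $x\sim\sigma$ is independent, a change of variables gives
$$(x\kappa,xg)\sim\mathbb P_{\sigma*\varphi},\qquad(\kappa x,gx)\sim\mathbb P_{\varphi*\sigma}.\tag{2}$$

All three theorems follow from the next one.

**Theorem 4.** There is $c=c(G)>0$ such that for every $\varepsilon\in(0,\frac12]$ there is $T_0$ with the following property. Let $a\in S^+$ with $T=\log\delta(a)\ge T_0$. Let $\kappa$ be admissible, and suppose that
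$$\mathbb P^0\big(\kappa(B_1)\le e^{(1-\varepsilon)T}\big)\ge\varepsilon.\tag{3}$$
Then $\mathbb P\big(\kappa(B_{\varepsilon T}\,a\,B_{\varepsilon T})=0\big)\le e^{-c\varepsilon T}$.

**Corollary 5.** Let $G'$ be a Lie group, possibly trivial, with Haar measure $m'$. Let $\Gamma<G\times G'$ be a lattice of covolume $v$ with dense projection to $G'$. Let $O\subset G'$ be compact, of positive measure. Suppose that
$$\#\big(z\Gamma z^{-1}\cap(B_1\times O^{-1}O)\big)\le A$$
for at least half of all $z\in(G\times G')/\Gamma$. Let $\varepsilon,a,T$ be as in Theorem 4, with $vA/m'(O)\le e^{(1-\varepsilon)T}$.

Then, for independent uniform $y,z\in(G\times G')/\Gamma$, the set $y\Gamma z^{-1}$ meets $B_{\varepsilon T}aB_{\varepsilon T}\times O$ with probability at least $1-e^{-c\varepsilon T}$.

*Proof.* Put
$$\kappa=\frac{v}{m'(O)}\sum_{(g,g')\in y\Gamma z^{-1}}1_O(g')\,\mathrm{Dirac}_g.$$
Density of the projection makes $G$ ergodic on $(G\times G')/\Gamma$. So the law of $\kappa$ is invariant and ergodic under $G\times G$.

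Unfolding the integral over $y$ shows that $\mathbb E\kappa=m$. It also shows that the Palm measure is obtained by replacing $y\Gamma z^{-1}$ with $(e,w)z\Gamma z^{-1}$, where $w$ is uniform in $O$. Thus $\kappa(B_1)\le vA/m'(O)$ with Palm probability at least $\frac12$. Apply Theorem 4. ∎

*Proof of Theorem 1.* Write $X=\Gamma/\Lambda$. Apply Corollary 5 to $\Lambda$, with $G'$ trivial and with $\varepsilon'=c_1\varepsilon$ in place of $\varepsilon$, for a small $c_1=c_1(G)$. Since $\Lambda\subset\Gamma$, we may take $A$ to depend only on $\Gamma$. Also $v\asymp_\Gamma|X|$. So the hypotheses hold for large $|X|$.

Fix a compact set $\mathcal D\subset G$ of positive measure that injects into $G/\Gamma$. The elements of $\Gamma$ taking $\gamma_2\Lambda$ to $\gamma_1\Lambda$ form the set $\gamma_1\Lambda\gamma_2^{-1}$. Suppose this set misses $\mathcal D^{-1}B_{\varepsilon'T}aB_{\varepsilon'T}\mathcal D$. Then every $(y,z)\in\mathcal D\gamma_1\Lambda\times\mathcal D\gamma_2\Lambda$ is exceptional in Corollary 5.

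These product sets are disjoint, and each has probability $\asymp_\Gamma|X|^{-2}$. So there are $O_\Gamma(|X|^2e^{-c\varepsilon'T})$ such pairs. Every other pair is joined by some $\gamma$ with
$$\|\mathbf a(\gamma)-\mathbf a(a)\|\le2\varepsilon'T+O_\Gamma(1).$$
Since $\log|X|\le T\ll\|\mathbf a(a)\|$, the theorem follows. ∎

*Proof of Theorem 2.* The lower bound holds because balls of radius $R$ in $\mathbb X$ have volume $e^{(h+o(1))R}$.

For the upper bound, pass to a cover of bounded degree. We may then assume that $\Gamma$ is a lattice in a real group $G$ as above, with $\mathbb X=G/K$.

By weak uniform discreteness [Ge], there is an identity neighbourhood in the adjoint group, independent of $\Gamma$, which meets the image of $z\Gamma z^{-1}$ trivially for at least half of all $z$. A packing argument then gives a constant $A=A(G)$ in Corollary 5.

Choose $a$ on the ray where $\log\delta(a)=h|a|$, with $T=(1-\varepsilon')^{-1}\log v+O(1)$. We have
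$$d_M(\Gamma y^{-1}o,\Gamma z^{-1}o)=\min_{\gamma\in\Gamma}|y\gamma z^{-1}|.$$
Outside a set of probability $e^{-c\varepsilon'T}$, this is at most $T/h+2\varepsilon'T$. Take $\varepsilon'$ to be a small multiple of $\varepsilon$. ∎

*Proof of Theorem 3.* Fix $y_0\in Y$ and put $O_r=\{g':d_Y(g'y_0,y_0)\le r\}$. Then $m'(O_r)\asymp r^d$, and one value of $A$ works for all $r\le1$.

For $r=e^{-i}$, apply Corollary 5 with $T=di/(1-\varepsilon)+O(1)$ and $\|\tau(a)\|\asymp e^{T/\mathfrak d}$. The exceptional probabilities are summable in $i$. So for almost every $y=(y_1,y_2)$ and $z=(z_1,z_2)$ in $G\times G'$, and all large $i$, there is $(\gamma,\gamma')\in\Gamma$ with
$$d_Y(\gamma'z_2^{-1}y_0,\,y_2^{-1}y_0)\le e^{-i},\qquad\|\tau(\gamma)\|\ll_{y,z}e^{(1+O(\varepsilon))di/\mathfrak d}.$$
This gives the upper bound.

For the lower bound, fix $x$ and a bounded region of $Y$. By discreteness, at most $R^{\mathfrak d+o(1)}$ elements with $\|\tau(\gamma)\|\le R$ move $x$ into that region. Take $R=e^{(1-\varepsilon)di/\mathfrak d}$. The balls of radius $e^{-i}$ about these images have total volume summable in $i$. Apply Borel–Cantelli. ∎

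The rest of the paper proves Theorem 4. We work with sequences indexed by $j$, and often omit the index.

## 4. The stationary limit

**Proposition 6.** Let $\kappa_j$ be admissible. Let $\varphi_j$ be bi-$K$-invariant probability densities supported on compact sets $\Sigma_j$. Suppose that for some $r_j\to\infty$,
$$\mathbb P\big(\kappa_j(\Sigma_jB_{r_j})>0\big)\to0.$$
Fix $C$ and $p$. For each $j$, let $(\kappa,g_0,\dots,g_p)$ be random variables such that each pair $(\kappa,g_i)$ has law at most $C\,\mathbb P_{\varphi_j}$. Let $\zeta\sim\nu_0$ be independent of them.

Let $(\xi_0,\dots,\xi_p)$ be any limit in law of $(g_0\zeta,\dots,g_p\zeta)$. Then almost surely there is $\beta\in\Delta$ such that all the $\xi_i$ have the same image in $G/Q_\beta$.

*Proof.* **Step 1: averaging.** Put $\sigma_j=\frac1{n_j}\sum_{i=1}^{n_j}\mu^{*i}$, where $n_j\to\infty$ so slowly that $\sigma_j(B_{r_j})\to1$. By (F1),
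$$\Phi:=\varphi_j*\sigma_j=\sigma_j*\varphi_j.$$
The second expression gives $\|\mu*\Phi-\Phi\|_1\le2/n_j$ and $\Phi(xg)\le e^{\lambda|x|}\Phi(g)$.

Put $\psi(\kappa)=\int\Phi\,d\kappa$, so that $\mathbb E\psi=1$. Split $\Phi$ into its parts on and off $\Sigma_jB_{r_j}$. Cauchy–Schwarz gives
$$\mathbb E\sqrt\psi\le\mathbb P\big(\kappa(\Sigma_jB_{r_j})>0\big)^{1/2}+\sigma_j(G\setminus B_{r_j})^{1/2}\longrightarrow0.\tag{4}$$

Let $\mathcal F$ be the set of functions $F:G\to(0,\infty)$ with $F(e)=1$ and $F(xy)\le e^{\lambda|x|}F(y)$ for all $x,y$. It is compact and metrizable under locally uniform convergence. The group $G$ acts continuously on it by
$$(yF)(x)=F(xy)/F(y),$$
and fixes the constant function $\mathbf 1$. On the left-invariant set $\{0<\psi<\infty\}$, the formula $F_\kappa(x)=\psi(x\kappa)/\psi(\kappa)$ defines an equivariant map to $\mathcal F$.

Let $\Pi_j$ be the law of $(F_\kappa,g\zeta)$ under $\mathbb P_\Phi\otimes\nu_0$. By (2), $\|\mu*\Pi_j-\Pi_j\|\le2/n_j$. Pass to a subsequence along which $\Pi_j\to\Pi$. Then $\Pi$ is stationary on $\mathcal F\times G/P$.

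Let $\nu_j$ and $\nu$ be the marginals on $\mathcal F$. For continuous $f$,
$$\int f(yF)F(y)\,d\nu_j=\mathbb E\big[f(F_{y\kappa})\psi(y\kappa)\big]=\int f\,d\nu_j.\tag{5}$$
The same identity holds for $\nu$, and it extends to bounded Borel $f$.

**Step 2: $\nu(\{\mathbf 1\})=0$.** Let $\mathcal I$ be the $\sigma$-algebra of left-invariant events. The conditional intensity $\mathbb E[\kappa\mid\mathcal I]$ is a left-invariant measure, hence a random multiple of $m$. The multiple is also invariant under right translations, so it equals $1$ by ergodicity. Thus $\mathbb E[\psi\mid\mathcal I]=1$.

Take a continuous $\chi:\mathcal F\to[0,1]$ with $\chi(\mathbf 1)=1$. Put $f=\sqrt\psi\,\chi(F_\kappa)\in L^2(\mathbb P)$, with $f=0$ where $\psi=0$. For the left action we have $0\le f^G=\mathbb E[f\mid\mathcal I]\le1$. So by (4),
$$\|f^G\|^2=\mathbb E[ff^G]\le\mathbb E\sqrt\psi\to0.$$
By (F2b),
$$\int\|f(y\,\cdot)-f\|^2\,d\mu(y)\ge2(1-\rho)\big(\|f\|^2-\|f^G\|^2\big).$$
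The integrand on the left is at most $4$. Letting $j\to\infty$ gives
$$\iint\big(\sqrt{F(y)}\,\chi(yF)-\chi(F)\big)^2\,d\nu(F)\,d\mu(y)\ge2(1-\rho)\,\nu(\{\mathbf 1\}).$$
Now let $\chi$ decrease to the indicator of $\{\mathbf 1\}$. Since $\mathbf 1$ is a fixed point, the integrand tends to zero pointwise. It is dominated by $2F(y)+2$, which is integrable by (5). So $\nu(\{\mathbf 1\})=0$.

**Step 3: $F$ determines a partial flag.** Decompose $\nu$ into ergodic components, and decompose $\Pi$ accordingly. Almost all components of $\nu$ and $\Pi$ are stationary, and almost all components of $\nu$ satisfy (5).

An invariant measure satisfying (5) has $F(y)=1$ almost surely for each $y$, so it is the point mass at $\mathbf 1$. By Step 2, almost no component of $\nu$ is invariant.

By (F4), almost every component therefore has an equivariant map $\theta$ to some $G/Q_\beta$. Under the corresponding component of $\Pi$, the pair $(\theta(F),\xi Q_\beta)$ has a stationary law. By (F3), $\xi Q_\beta=\theta(F)$ almost surely.

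So for $\nu$-almost every $F$, the conditional measure $\Pi_F$ on $G/P$ is carried by a single fibre of $G/P\to G/Q_\beta$, for some $\beta=\beta(F)$.

**Step 4: the coupling.** Let $w\sim\sigma_j$ be independent of $(\kappa,g_0,\dots,g_p,\zeta)$. We now use the first expression for $\Phi$. By (2), each pair $(F_{\kappa w},g_iw\zeta)$ has law at most $C\Pi_j$.

The law of $w\zeta$ is $K$-invariant, so it is $\nu_0$. Hence $(g_iw\zeta)_i$ and $(g_i\zeta)_i$ have the same joint law.

Pass to a joint limit $(F,\xi_0,\dots,\xi_p)$. Each $(F,\xi_i)$ has law at most $C\Pi$. So almost surely every $\xi_i$ lies in the fibre carrying $\Pi_F$. ∎

## 5. Boxes

In §§5–6, $\kappa$ has law $\mathbb P^0$. All constants are independent of the admissible random measure.

For each $\beta\in\Delta$, fix $a_\beta\in S$ with $|\beta(a_\beta)|>1$ and $\alpha(a_\beta)=1$ for the other simple roots $\alpha$. For $s\in\mathbb Z^\Delta$ put $a^s=\prod a_\beta^{s_\beta}$. Order $\mathbb Z^\Delta$ coordinatewise, and write $e_\beta$ for its basis vectors.

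Let $N_0\subset N$ and $N_0^+\subset N^+$ be exponentials of products of small closed balls about $0$ in the root spaces. Let $Z_0$ be a small compact identity neighbourhood in $Z$. We arrange that $N_0Z_0$ and $N_0^+$ lie in $B_1$. For $s\le t$, define
$$W(s,t)=(a^sN_0a^{-s})\,Z_0\,(a^tN_0^+a^{-t}),\qquad M(s,t)=\kappa(W(s,t)),$$
$$E_R(s,t)=a^sB_R\,a^{t-s}B_R\,a^{-t}.$$
The box $W(s,t)$ is contained in $E_1(s,t)$. It grows as $s$ decreases or $t$ increases. By conjugation invariance, the law of the array $M$ is invariant under $(s,t)\mapsto(s+x,t+x)$.

For a lattice, $M(s,t)/v$ roughly counts the segments in the quotient that have the same shape and endpoints as the segment from $a^so$ to $a^to$.

The group $H=NZ\times N^+$ acts on $G$ by $(x,y)\cdot g=xgy^{-1}$. We identify $H$ with the open cell $NZN^+$ through $h\mapsto h\cdot e$. Then $m$ restricts to a left Haar measure on $H$. By conjugation invariance, (1) becomes
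$$\mathbb E\int_Hf(\kappa,h)\,d\kappa(h)=\int_H\mathbb E^0f(h\cdot\kappa,h)\,dm(h).\tag{6}$$
The box $W(s,t)$ is the image of $W(0,0)$ under an automorphism of $H$ that multiplies $m$ by $\delta(a^{t-s})$.

A *sample from $W$* is a random element $\gamma$ whose conditional law given $\kappa$ is $\kappa|_W/\kappa(W)$.

**Lemma 7.** Let $s\le t$ and $W=W(s,t)$.

1. $\mathbb E^0[1/\kappa(W)]\le C/\delta(a^{t-s})$.
2. $\mathbb E^0[\kappa(E_R(s,t))/\kappa(W)]\le C_R$.
3. If $\gamma$ is a sample from $W$, then $\gamma^{-1}\cdot\kappa$ has law at most $C\,\mathbb P^0$. Here the inverse is taken in $H$.

*Proof.* Products and inverses in this proof are taken in $H$. Fix a compact symmetric identity neighbourhood whose square lies in $W(0,0)$. Let $V$ be its image under the automorphism above. Then $m(V)\asymp m(VW)\asymp\delta(a^{t-s})$, and $hW\supset V$ for $h\in V$.

Suppose that nonnegative functions $\Psi,\Psi^*$ satisfy $\Psi(h^{-1}\cdot\kappa)\le\Psi^*(\kappa)$ for all $h\in V$. By (6),
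$$m(V)\,\mathbb E^0\frac{\Psi(\kappa)}{\kappa(W)}=\mathbb E\int_V\frac{\Psi(h^{-1}\cdot\kappa)}{\kappa(hW)}\,d\kappa(h)\le\mathbb E\Psi^*.$$

For part 1, take $\Psi=\Psi^*=1$.

For part 2, take $\Psi=\kappa(E_R)$ and $\Psi^*=\kappa(E_{R+1})$, and use (F1).

For part 3, let $f\ge0$ and take $\Psi=\int_Wf(\gamma^{-1}\cdot\kappa)\,d\kappa(\gamma)$. Let $\Psi^*$ be the same integral over $VW$. By (6), $\mathbb E\Psi^*=m(VW)\,\mathbb E^0f$. ∎

In particular $0<M(s,t)<\infty$ almost surely. For $s+e_\beta\le t$, put
$$X_\beta(s,t)=\log\frac{M(s,t)}{M(s+e_\beta,t)}\ge0.$$
Part 2 of the lemma gives
$$\mathbb E^0e^{X_\beta(s,t)}\le C,\qquad\mathbb E^0\frac{M(s,t+e_\beta)}{M(s,t)}\le C.\tag{7}$$

**Lemma 8.** If $s\le t$ and some coordinate of $t-s$ is zero, then for all $x\in\mathbb Z^\Delta$,
$$\|\log M(s+x,t+x)-\log M(s,t)\|_{L^2(\mathbb P^0)}\le C.$$

*Proof.* We may assume that $s=0$ and $t_\beta=0$. Let $L$ be the centralizer of $\{a_\alpha:\alpha\ne\beta\}$. It is closed and nonamenable, and it commutes with $a^t$. So for $q$ in a fixed ball of $L$, the conjugates of $W(0,t)$ by $q^{\pm1}$ lie in $E_R(0,t)$ for a fixed $R$.

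Put $f=\log M(0,t)$, and let $G$ act by conjugation. Lemma 7(2) bounds both $\mathbb E^0e^{qf-f}$ and $\mathbb E^0e^{f-qf}$. Hence $\|qf-f\|_2\le C$.

The same bound holds for the truncations $f_n=\max(-n,\min(f,n))$. By (F2a), $\|f_n-f_n^G\|_2\le C'$. So $\|gf_n-f_n\|_2\le2C'$ for every $g\in G$. Apply Fatou's lemma. ∎

## 6. General position

For $n\in N$ and $\alpha\in\Delta$, let $n^{(\alpha)}$ be the component of $\log n$ in $\mathfrak g_{-\alpha}$. Put $N^\alpha=\{n:n^{(\alpha)}=0\}$. Then $N\cap Q_\alpha\subset N^\alpha$.

**Lemma 9.** Let $x\in G\setminus Q_\beta$.

1. For almost every $q\in P$, we have $qx\notin N^\beta P$.
2. Let $\alpha\in\Delta$, and suppose that $\beta$ is an element of $J\subset\Delta$ nearest to $\alpha$ in the Dynkin diagram. Then for almost every $q\in P_J$, we have $qx\notin Q_\alpha P_J$.

*Proof.* By [Ti], there is an irreducible rational representation whose highest restricted weight space is a line $kv$ with stabilizer $Q_\beta$. Let $\omega$ be its highest weight. The vectors killed by $\operatorname{Lie}N^+$ are exactly those in $kv$. For a simple root $\alpha'$, the character $\omega-\alpha'$ is a weight only when $\alpha'=\beta$.

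The span of $Pxv$ is a sum of weight subspaces, and it is not contained in $kv$. Choose a maximal weight $\omega'\ne\omega$ occurring in it. A nonzero vector of this weight is not killed by all the simple root spaces, since these generate $\operatorname{Lie}N^+$. By maximality, $\omega-\omega'$ is a simple root. So $\omega'=\omega-\beta$.

The $(\omega-\beta)$-component of $qxv$ is thus a nonzero regular function of $q\in P$. Since $P$ is Zariski connected, this function is nonzero almost everywhere. That component vanishes on $N^\beta Pv$, which proves part 1.

For part 2, let $\beta=\alpha_0,\dots,\alpha_p=\alpha$ be the path in the diagram. The roots $\alpha_1,\dots,\alpha_p$ are not in $J$. So $w=s_{\alpha_p}\cdots s_{\alpha_1}$ has a representative in $P_J$ and fixes $\omega$.

The weight $\omega-w\beta$ therefore occurs in the span of $P_Jxv$. Hence the corresponding component of $qxv$ is nonzero for almost every $q\in P_J$.

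The root $w\beta$ has a positive $\alpha$-coefficient. On the other hand, every weight occurring in the span of $Q_\alpha P_Jv$ differs from $\omega$ by a combination of $\Delta\setminus\{\alpha\}$. This proves part 2. ∎

**Lemma 10.** Consider a sequence of admissible random measures and vectors $t_j\ge0$ supported in a fixed nonempty set $J$. Let $\gamma_j$ be a sample from $W(0,t_j)$. Let $n$ be a limit in law of the $N$-components of the $\gamma_j$. Let $\alpha\in\Delta$, and let $\beta\in J$ be nearest to $\alpha$. Then almost surely
$$n\notin Q_\beta\ \Longrightarrow\ n^{(\alpha)}\ne0.$$

*Proof.* Let $Q$ be either $P$ or $P_J$. Let $\vartheta$ be normalized Haar measure on $Q\cap B_1$. Call a compact set $\Omega\subset G/Q$ *thin* if $\vartheta\{q:q\xi\in\Omega\}=0$ for every $\xi\in G/Q$. We claim that if $\Omega$ is thin, then $nQ\notin\Omega$ almost surely.

Let $\Omega_\eta$ be the closed $\eta$-neighbourhood of $\Omega$. The functions $\xi\mapsto\vartheta\{q:q\xi\in\Omega_\eta\}$ are upper semicontinuous and decrease to zero as $\eta\downarrow0$. By compactness, their suprema $\epsilon(\eta)$ tend to zero.

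Write $t=t_j$, $W=W(0,t)$ and $A=\{g\in W:gQ\in\Omega_\eta\}$. For $q\in Q\cap B_1$, the elements $a^{-t}qa^t$ are uniformly bounded. Indeed, this conjugation fixes the Levi factor of $P_J$ and does not expand its unipotent radical. So there are fixed $R,R'$ such that, with $E=E_R(0,t)$,
$$W\subset qEq^{-1}\subset E_{R'}(0,t).$$

Since $\kappa(A)/\kappa(W)\le1$, this ratio is at most its square root. Cauchy–Schwarz, Lemma 7(2) and conjugation invariance give
$$\left(\mathbb E^0\frac{\kappa(A)}{\kappa(W)}\right)^2\le\mathbb E^0\frac{\kappa(qEq^{-1})}{\kappa(W)}\cdot\mathbb E^0\frac{\kappa(A)}{\kappa(qEq^{-1})}\le C\,\mathbb E^0\frac{\kappa(q^{-1}Aq)}{\kappa(E)}.$$
If $g\in q^{-1}Aq$, then $g\in E$ and $qgQ\in\Omega_\eta$. Averaging over $q\sim\vartheta$ therefore bounds the right side by $C\epsilon(\eta)$.

So the probability that $\gamma_jQ\in\Omega_\eta$ is at most $(C\epsilon(\eta))^{1/2}$, uniformly in $j$. The coset $\gamma_jQ$ equals that of the $N$-component of $\gamma_j$, so the claim follows.

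Now take $Q=P_J$. The image of a compact subset of $(N\cap Q_\alpha)\setminus Q_\beta$ is thin. To see this, let $\xi=xP_J$. If $x\in Q_\beta$, the $P_J$-orbit of $\xi$ misses that image. Otherwise use Lemma 9(2). Exhausting by compact sets shows that, almost surely, $n\notin Q_\beta$ implies $n\notin Q_\alpha$.

Finally take $Q=P$. In the same way, Lemma 9(1) for the root $\alpha$ shows that compact subsets of $N^\alpha\setminus Q_\alpha$ have thin image. So, almost surely, $n\notin Q_\alpha$ implies $n^{(\alpha)}\ne0$. ∎

## 7. Box masses cannot grow in all directions at once

**Proposition 11.** Let $\kappa_j$ be admissible. Let $b=b_j\in\mathbb Z^\Delta$ have all its coordinates tending to infinity. Suppose that for some $r_j\to\infty$,
$$\mathbb P\big(\kappa_j(B_{r_j}a^bB_{r_j})>0\big)\to0.\tag{8}$$
Fix a nonempty $J\subset\Delta$. For $\beta\in J$, let $s^\beta,t^\beta$ be vectors supported in $J$, depending arbitrarily on $j$, such that
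$$s^\beta\ge0,\qquad(s^\beta)_\beta=0,\qquad s^\beta+e_\beta\le t^\beta\le b.$$
Then $\mathbb E^0\prod_{\beta\in J}X_\beta(s^\beta,t^\beta)\to0$.

*Proof.* Write $X_\beta=X_\beta(s^\beta,t^\beta)$. By the exponential moment bound (7), it suffices to prove that
$$\mathbb E^0\prod_{\beta\in J}(1-e^{-X_\beta})\to0.$$
Suppose instead that this expectation is at least $\eta>0$ along a subsequence.

Given $\kappa\sim\mathbb P^0$, take independent samples $\gamma_\beta$ from $W(s^\beta,t^\beta)$. Let $n_\beta\in N_0$ be their $N$-components, and put $\tilde n_\beta=a^{-s^\beta}n_\beta a^{s^\beta}\in N_0$. Pass to a joint limit in law of $(n_\beta,\tilde n_\beta)_{\beta\in J}$. We prove two contradictory statements about this limit.

**Claim A.** *With probability at least $\eta$, no $Q_\alpha$ contains all the $n_\beta$.*

Let $\Lambda_\beta$ be the closure of $N_0\setminus a_\beta N_0a_\beta^{-1}$. Its elements have a coordinate bounded away from zero in some root space whose root involves $\beta$. So $\Lambda_\beta$ is a compact set disjoint from $Q_\beta$.

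Given $\kappa$, the sample $\gamma_\beta$ falls outside $W(s^\beta+e_\beta,t^\beta)$ with probability $1-e^{-X_\beta}$. In that case $\tilde n_\beta\in\Lambda_\beta$. So in the limit, with probability at least $\eta$, we have $\tilde n_\beta\notin Q_\beta$ for all $\beta\in J$.

Work on this event. Take any $\alpha\in\Delta$, and let $\beta\in J$ be nearest to it. Lemma 10, applied after conjugating by $a^{-s^\beta}$, gives $\tilde n_\beta^{(\alpha)}\ne0$ almost surely.

Either $\alpha=\beta$ or $\alpha\notin J$. In both cases $(s^\beta)_\alpha=0$. Hence $n_\beta^{(\alpha)}=\tilde n_\beta^{(\alpha)}\ne0$, and so $n_\beta\notin Q_\alpha$.

**Claim B.** *Almost surely, some $Q_\alpha$ contains all the $n_\beta$.*

Put $W=W(0,b)$, which contains every $\gamma_\beta$. Add an index $0$, with $\gamma_0=n_0=e$. Let $h=(x,y)\in H$ be uniform in $W$ and independent of everything else. Put
$$\kappa'=(h\cdot\kappa)a^b,\qquad g_i=(h\cdot\gamma_i)a^b\qquad(i\in J\cup\{0\}).$$

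We check the hypothesis of Proposition 6. Taking products in $H$, we have
$$h\cdot\kappa=(h\gamma_i)\cdot(\gamma_i^{-1}\cdot\kappa).$$
The modular function of $H$ and its reciprocal are uniformly bounded on $W$. So, given $(\kappa,\gamma_i)$, the element $h\gamma_i$ has density at most $C/m(W)$, supported on $W^2$. By Lemma 7(3), $\gamma_i^{-1}\cdot\kappa$ has law at most $C\mathbb P^0$. By (6), the law of $(h\cdot\kappa,h\gamma_i)$ is therefore at most
$$C\,m(W)^{-1}\,1_{W^2}(g)\,\kappa(dg)\,\mathbb P(d\kappa).$$

As a subset of $G$, $W^2a^b$ lies in $\Sigma=B_2a^bB_2$. Also $m(\Sigma)\asymp m(W)$ by (F1). So each $(\kappa',g_i)$ has law at most $C\mathbb P_\varphi$, where $\varphi$ is the uniform density on $\Sigma$. By (8), Proposition 6 applies.

We can write $g_i=x\,n_i\,z_i\,a^b\,\bar n_i$, where $x\in N_0Z_0$, $z_i\in Z_0$ and $\bar n_i\in N_0^+N_0^+$. All coordinates of $b$ tend to infinity, so $a^b$ contracts the conull cell $NP/P$ to the point $eP$. The law of $\bar n_i\zeta$ is at most $C\nu_0$. Hence $a^b\bar n_i\zeta\to eP$ in probability.

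Along a further subsequence, $(g_i\zeta)_i$ therefore has the same limit in law as $(xn_iP)_i$. By Proposition 6, the limiting points have a common image in some $G/Q_\alpha$. Since $n_0=e$, this says that every $n_\beta$ lies in $Q_\alpha$.

Claims A and B contradict each other. ∎

## 8. Proof of Theorem 4

Put $c=|\log\rho|/(2R_0)$. Suppose the theorem fails for some $\varepsilon$. Then there is a sequence of pairs $(\kappa,a)$, with $T\to\infty$, which satisfy (3) and for which the event
$$\mathcal E'=\{\kappa(B_{\varepsilon T}aB_{\varepsilon T})=0\}$$
has probability greater than $e^{-c\varepsilon T}$.

**Step 1: a smaller set is rarely hit.** Let
$$\mathcal E=\{\kappa(B_{\varepsilon T/2}\,a\,B_{\varepsilon T/2})>0\},\qquad n=\lfloor\varepsilon T/(2R_0)\rfloor.$$
Let $\mathcal A$ be the operator on $L^2(\mathbb P)$ that averages by $\mu_0^{*n}$ on both the left and the right. It has norm at most $\rho^n$ on functions of mean zero. To see this, apply (F2b) to the right action on the left-invariant functions, and to the left action on their orthogonal complement.

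Since $\mu_0^{*n}$ is supported in $B_{\varepsilon T/2}$, we have $\langle\mathcal A1_{\mathcal E'},1_{\mathcal E}\rangle=0$. Therefore $\mathbb P(\mathcal E)\mathbb P(\mathcal E')\le\rho^{2n}$. By the choice of $c$,
$$\mathbb P(\mathcal E)\to0.\tag{9}$$

**Step 2: a coarse grid.** Choose $v\in\mathbb Z_{\ge0}^\Delta$ such that $|a^{-1}a^v|=O(1)$. Then $\|v\|\asymp T$. For a small fixed $\eta\in(0,1)$, put
$$\ell=\lfloor\eta T\rfloor,\qquad u_\beta=\lfloor v_\beta/\ell\rfloor,\qquad b_\beta=\ell(u_\beta+1).$$
The vector $u$ is bounded, so we may assume it is constant along the sequence. If $\eta$ is small enough in terms of $\varepsilon$, then for large $T$,
$$\delta(a^{\ell u})\ge e^{(1-\varepsilon/2)T},\qquad|a^{-1}a^b|\le\varepsilon T/4.\tag{10}$$
By (9) and (10), hypothesis (8) holds.

For $s\le t$ in $\mathbb Z^\Delta$, define under $\mathbb P^0$
$$D_j(s,t)=\frac1\ell\log\frac{M(\ell s,\ell t)}{M(0,0)}.$$
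By (7) and telescoping, each entry is bounded in $L^1$. Pass to a subsequence along which the whole countable array converges in law to an array $D$. We have $D(0,0)=0$. We claim that almost surely $D$ has two further properties.

**(I)** If $t-s$ has a zero coordinate, then $D(s+x,t+x)=D(s,t)$ for every $x$.

**(II)** For every $s$ and every nonempty $J\subset\Delta$, there is $\beta\in J$ such that
$$D(s-e_\beta,t)=D(s,t)$$
for *all* $t$ with $0\le t-s\le u$ and $\operatorname{supp}(t-s)\subset J$.

Property (I) follows from Lemma 8.

For (II), fix $s$ and $J$, and fix one such vector $t^\beta$ for each $\beta\in J$. Telescoping gives
$$\prod_{\beta\in J}\big(D_j(s-e_\beta,t^\beta)-D_j(s,t^\beta)\big)=\ell^{-|J|}\sum_{i\in\{1,\dots,\ell\}^J}\ \prod_{\beta\in J}X_\beta(\ell s-i_\beta e_\beta,\ \ell t^\beta).$$
Regard $i$ as a vector supported in $J$. In the term indexed by $i$, translate all arguments by $i-\ell s$. This does not change the expectation of that term. The arguments become
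$$\big(i-i_\beta e_\beta,\ \ \ell(t^\beta-s)+i\big),$$
and these satisfy the conditions of Proposition 11.

That proposition allows arbitrary sequences of arguments. So the expectations of the terms tend to zero uniformly in $i$. Hence, almost surely,
$$\prod_{\beta\in J}\big(D(s-e_\beta,t^\beta)-D(s,t^\beta)\big)=0.$$
There are only countably many choices of $s$, $J$ and $(t^\beta)$. If (II) failed, one of these choices would make every factor nonzero. This proves (II).

**Step 3: every shape is attained.** We claim that any array with $D(0,0)=0$, (I) and (II) has the following property:

> For every integer vector $w$ with $0\le w\le u$, there is $x$ with $-w\le x\le0$ and $D(x,x+w)=0$.

We use induction on the size of $J=\operatorname{supp}w$. The case $J=\emptyset$ is clear. Suppose $J\ne\emptyset$. The inductive hypothesis and (I) give
$$D(0,t)=0\quad\text{whenever }0\le t\le u\text{ and }\operatorname{supp}t\subsetneq J.\tag{11}$$

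Put $s_0=0$. Given $s_i$, let $\beta_i\in J$ be provided by (II) at $s_i$, and put $s_{i+1}=s_i-e_{\beta_i}$. Stop at the first index $p$ for which $t:=s_p+w$ has a zero coordinate in $J$.

Then $0\le t\le w$ and $\operatorname{supp}t\subsetneq J$. So $D(s_0,t)=0$ by (11). For each $i<p$, the vector $t-s_i$ lies between $0$ and $w$. So $D(s_{i+1},t)=D(s_i,t)$ by the choice of $\beta_i$. Hence $D(s_p,s_p+w)=0$, and $x=s_p$ proves the claim.

**Step 4: contradiction.** Apply Step 3 with $w=u$. With Palm probability tending to $1$, there is $x$ with $-u\le x\le0$ and $D_j(x,x+u)<\varepsilon/4$.

We have $W(0,0)\subset B_1$, after shrinking the fixed sets $N_0,Z_0,N_0^+$ at the outset if necessary. So (3) gives $M(0,0)\le e^{(1-\varepsilon)T}$ with Palm probability at least $\varepsilon$. Since $\ell\le T$, we obtain
$$\mathbb P^0\Big(\min_{-u\le x\le0}M(\ell x,\ell x+\ell u)\le e^{(1-3\varepsilon/4)T}\Big)\ge\varepsilon-o(1).$$

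On the other hand, Lemma 7(1), Markov's inequality and (10) give, for each $x$,
$$\mathbb P^0\big(M(\ell x,\ell x+\ell u)\le e^{(1-3\varepsilon/4)T}\big)\le\frac{Ce^{(1-3\varepsilon/4)T}}{\delta(a^{\ell u})}\le Ce^{-\varepsilon T/4}.$$
The number of vectors $x$ is fixed, so these two bounds are incompatible for large $T$. This proves Theorem 4, and with it Theorems 1–3. ∎
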